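\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\C}{\mathbb{C}_{\p}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ks}{k^{\mathrm{sep}}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\GL}{GL}
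\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Real quadratic singular moduli over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We formulate and prove the counterparts over global function fields of the conjectures of Darmon and Vonk on rigid meromorphic cocycles. The base field, the characteristic and the level are arbitrary. If the divisor of a cocycle comes from finitely many orbits of real quadratic points, then its values at the other real quadratic points are algebraic. After a normalization, they lie in the predicted class fields, obey a Shimura reciprocity law, and factor according to weighted overlaps of geodesics attached to quaternion algebras. The proof turns a closed geodesic at the ``real'' place into a divisor of CM points on a Drinfeld modular curve whose pole is the other place. As an application, we obtain generators for class fields of real quadratic function fields over auxiliary dihedral extensions.
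\end{abstract}

\maketitle

\section{Introduction}

Let $\tau$ be an imaginary quadratic point of the upper half-plane. The singular modulus $j(\tau)$ generates a ring class field of $\Q(\tau)$, and Shimura's reciprocity law describes its conjugates. Gross and Zagier \cite{GZ} showed that the prime factors of a difference $j(\tau_1)-j(\tau_2)$ are governed by pairs of embeddings into definite quaternion algebras.

Real quadratic points do not lie in the upper half-plane, but many of them lie in Drinfeld's $p$-adic half-plane. Darmon and Vonk \cite{DV} replace $j$ by a \emph{rigid meromorphic cocycle}, a class
\[
J\in H^1\big(\SL_2(\Z[1/p]),\cM^\times\big)
\]
with values in the nonzero meromorphic functions on the latter space. The stabilizer of a real quadratic point $\tau$ is generated up to sign by one element $\gamma_\tau$, and they put $J[\tau]=J(\gamma_\tau)(\tau)$. They conjecture that these $p$-adic numbers lie in composita of ring class fields, that they satisfy a reciprocity law, and that their factorizations are given by weighted intersection numbers of geodesics on Shimura curves.

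In this paper we settle the corresponding three questions over every global function field.

\subsection{Preliminaries on RM points and cocycles}\label{sec:prelim}

Let $k$ be a global function field and $S=\{\infty,\p\}$ a set of two distinct places. The place $\infty$ plays the part of the real place, and $\p$ that of $p$. Write $R$ for the ring of $S$-integers, and $\A^S$ and $\A^{\p}$ for the adeles away from $S$ and from $\p$. Let $\C$ be a completed algebraic closure of $k_\p$, and put $\Omega=\C\setminus k_\p$. We fix an embedding of the separable closure $\ks\subset\C$ into an algebraic closure of $k_\infty$.

Let $G=\PGL_2$, and let $G_+\subset G(k)$ consist of the elements with $\ord_\infty\det$ even. Fix an open subgroup $U\subset G(\widehat R)$. The group $G_+$ acts on
\[
\cX:=\Omega\times G(\A^S)/U .
\]
It acts by $(\gamma f)(x)=f(\gamma^{-1}x)$ on the group $\cM^\times$ of meromorphic functions on $\cX$ that are nonzero on every component.

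Let $\cT$ be the Bruhat--Tits tree of $G(k_\infty)$, with standard vertex $v_0$. Split its vertex set as $\cV=\cV_0\sqcup\cV_1$ by the parity of the distance to $v_0$. Let $\cE$ be its set of edges, each directed from $o(e)\in\cV_0$ to $t(e)\in\cV_1$. An oriented path $c$ defines a function $c:\cE\to\{0,\pm1\}$, and the \emph{overlap} of two paths with finitely many common edges is
\[
\langle c,c'\rangle:=\sum_{e\in\cE}c(e)c'(e).
\]

A point $x=(\tau,g)\in\cX$ is an \emph{RM point} if $K_x:=k(\tau)$ is a quadratic extension of $k$ in which $\infty$ splits. Then $\p$ does not split in $K_x$. Both $\tau$ and its conjugate $\bar\tau$ are ends of $\cT$, and we let $c_x$ be the geodesic from $\bar\tau$ to $\tau$. By the unit theorem, the stabilizer of $x$ in $G_+$ acts on $c_x$ through an infinite group of translations, with kernel of finite order $w_x$. Choose $\gamma_x$ in the stabilizer giving the least positive translation. The derivative $\varepsilon_x:=\gamma_x'(\tau)$ is an $S$-unit of $K_x$ of norm one and infinite order.

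Define $\iota_x:K_x\to\Mat_2(k)$ by $\iota_x(a)\binom{\tau}{1}=a\binom{\tau}{1}$. Let $W_x$ be the group of ideles $a$ of $K_x$ away from $S$ with $\iota_x(a)gU=gU$. Let $K_{x,\infty}^+\subset(K_x\otimes k_\infty)^\times$ consist of the elements whose norm has even valuation. The \emph{narrow ring class field} $H_x$ is the abelian extension of $K_x$ belonging to
\[
K_x^\times\cdot K_{x,\p}^\times\cdot K_{x,\infty}^+\cdot W_x .
\]
For $\sigma\in\Gal(\ks/K_x)$, write $\sigma|_{H_x}$ as the Artin symbol of an idele $a$ with $a_\infty\in K^+_{x,\infty}$, and put
\[
\sigma*x:=(\tau,\iota_x(a^S)g).
\]
The Artin map is normalized as in Theorem~\ref{thm:facts}(4). The $G_+$-orbit of $\sigma*x$ is well defined, and it is that of $x$ exactly when $\sigma$ fixes $H_x$.

An \emph{RM divisor} is a finite integral combination $D=\sum n_x(x)$ of $G_+$-orbits of RM points. Let $H_D$ be the compositum of the fields $H_x$ with $n_x\ne0$.

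\begin{defn}
An \emph{RM cocycle with divisor $D$} is a cocycle $J\in Z^1(G_+,\cM^\times)$ such that
\[
\dv J(\gamma)=\sum_{x}n_xw_x\big\langle[\gamma v_0,v_0],c_x\big\rangle\cdot x,\qquad\gamma\in G_+ ,
\]
where $x$ runs over all RM points of $\cX$. Its \emph{value} at an RM point $y$ with $n_y=0$ is
\[
J[y]:=J(\gamma_y^{-1})(y)\in\C^\times .
\]
\end{defn}

This is the shape of the divisors in \cite{DV}, with overlaps in the tree replacing crossing numbers in the upper half-plane. Another choice of $\gamma_y$ changes $J[y]$ by at most a root of unity.

Finally, the quotient $G_+\backslash(\cX\times\cE)$ is an affine algebraic curve $Y$ defined over $k$ (see Section~\ref{sec:curves}). Let $X$ be its smooth compactification. Put
\begin{equation}\label{eq:Z}
Z_x:=\sum_{e\in\langle\gamma_x\rangle\backslash c_x}c_x(e)\,[x,e],\qquad Z_D:=\sum n_xZ_x .
\end{equation}
We call $D$ \emph{principal} if $Z_D$ is a principal divisor on $X_{\C}$. In that case Section~\ref{sec:construct} attaches to $D$ a canonical RM cocycle $J_D$ with divisor $D$.

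\subsection{Main theorem}

Let $\q\notin S$ be a place. We call $\q$ \emph{good} if $U=G(O_\q)\times U^\q$. We say that an RM point $x$ is \emph{maximal at $\q$} if $W_x$ contains the units of $K_x\otimes k_\q$ that are integral with integral inverse.

\begin{thm}\label{thm:main}
Let $J$ be an RM cocycle with divisor $D$. There are an integer $N\ge1$ and a function $m:G_+\backslash G(\A^S)/U\to\Z$ such that $ND$ is principal and
\begin{equation}\label{eq:structure}
J[y]^N=\varepsilon_y^{\,m(g)}\,J_{ND}[y]
\end{equation}
for all RM points $y=(\tau,g)$ outside the support of $D$.

Now let $D=\sum n_x(x)$ be principal, and let $y$ be an RM point outside its support.
\begin{itemize}
\item[(1)] (Algebraicity) $J_D[y]\in H_DH_y$.
\item[(2)] (Reciprocity) If $\sigma\in\Gal(\ks/k)$ fixes $K_y$ and all $K_x$ with $n_x\neq0$, then
\[
\sigma\big(J_D[y]\big)=J_{\sigma*D}[\sigma*y].
\]
\item[(3)] (Symmetry) If $D'$ is principal with support disjoint from that of $D$, then $J_D[D']=J_{D'}[D]$, values being extended multiplicatively.
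\item[(4)] (Factorization) Suppose that $K_x\ne K_y$ whenever $n_x\ne0$. Let $\q$ be good, and let $\ord$ be an extension of $\ord_\q$ to $\ks$. If $\q$ splits in $K_y$, then $\ord J_D[y]=0$. Otherwise, assume that $y$ and all $x$ in the support of $D$ are maximal at $\q$, and that $\q$ does not ramify in both $K_x$ and $K_y$ for any such $x$. Then
\[
\ord J_D[y]=\sum_{(x)}n_x\sum_{b}m_\q(\psi_x,b\psi_yb^{-1})\,\langle c_x',b\,c_y'\rangle,
\]
where:
\begin{itemize}
\item[$\bullet$] $(x)$ runs over the orbits in $D$ for which $\q$ does not split in $K_x$;
\item[$\bullet$] $B$ is the quaternion algebra over $k$ ramified exactly at $\p$ and $\q$;
\item[$\bullet$] the embedding $\psi_x:K_x\to B$, its oriented axis $c'_x$ in $\cT$ and the level structure $g'_x$ form the reduction of $x$ (see Section~\ref{sec:red});
\item[$\bullet$] $b$ runs over the elements of $B^\times/k^\times$ with $bg'_y=g'_x$ whose norm has even valuation at $\infty$, modulo $\psi_x(\gamma_x)^\Z$ on the left and $\psi_y(\gamma_y)^\Z$ on the right;
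\item[$\bullet$] $m_\q(\psi,\psi')=1/2$ if $\q$ ramifies in one of the two fields, and otherwise it is the largest $n\geq1$ with $\psi'(O_{K_y,\q})\subset\psi(O_{K_x,\q})+\q^{n-1}O_{B,\q}$.
\end{itemize}
\end{itemize}
In particular, every value of every RM cocycle is algebraic over $k$.
\end{thm}

\begin{rem}
(1) By Shapiro's lemma, $H^1(G_+,\cM^\times)$ is a finite product of cohomology groups of the $S$-arithmetic groups $\Gamma_g=G_+\cap gUg^{-1}$. For $k=\mathbb F_q(T)$ with its usual place $\infty$ and $U=G(\widehat R)$, the group $\Gamma_1=G_+\cap\PGL_2(\mathbb F_q[T,1/\p])$ is the analogue of $\SL_2(\Z[1/p])$.

(2) The cocycles of \cite{DV} automatically have their zeros and poles at RM points. Here a hypothesis on the divisor is necessary, since without one the values can be transcendental (Remark~\ref{rem:trans}).

(3) Classical real quadratic singular moduli are antisymmetric (see \cite{Sp}). Part (3) differs because the overlap pairing is symmetric.

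(4) Principal divisors are plentiful. A polynomial in one Hecke operator turns any RM point into a nonzero principal divisor (Lemma~\ref{lem:hecke}).

(5) We do not compute the valuations at $S$, at the level, or at the finitely many places excluded in part (4). The method does not apply to the original conjectures over $\Q$.
\end{rem}

\subsubsection*{Earlier work}
Over number fields, Darmon, Pozzi and Vonk \cite{DPV} proved algebraicity for the Dedekind--Rademacher cocycle, which has no zeros or poles. Darmon, Gehrmann and Lipnowski \cite{DGL} extended the conjectures to orthogonal groups. A variant for CM points on Shimura curves was proposed by Giampietro and Darmon \cite{GD} and proved by Daas \cite{Da}. That variant, in which the values come from functions on an algebraic curve, is the closest in spirit to what follows.

Over function fields, Dorman \cite{Do} factored differences of CM singular moduli. Longhi \cite{Lo} used non-archimedean integration on Drinfeld modular curves to study Heegner points and $\mathcal L$-invariants. We know of no earlier treatment of meromorphic cocycles in this setting. Our computation of valuations follows the method of \cite{GZ}.

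\subsection{Strategy of the proof}

Any place of a function field can serve as the pole for Drinfeld modules. We take $\p$ as the pole. Then $K_x$ becomes imaginary, an edge of $\cT$ becomes an Iwahori level structure at $\infty$, and the closed geodesic $\langle\gamma_x\rangle\backslash c_x$ becomes the CM divisor $Z_x$. The main step is to show that an abstract RM cocycle satisfies
\[
J[y]^N=\varphi(Z_y)
\]
for a \emph{rational} function $\varphi$ with divisor $NZ_D$ on $Y$ (Proposition~\ref{prop:key}).

Hilbert's Theorem 90 produces a meromorphic $\varphi$, which may have essential singularities and extra zeros at transcendental points. Weierstrass products remove the singularities. The extra zeros can be removed because $Z_D$ is a cycle in the direction of the tree and because a Laplacian on the Jacobian is an isogeny. The remaining assertions then follow from the theory of complex multiplication.

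\subsection{Application to class fields}

The values are not degenerate: one of them already separates all the conjugates of a given RM point.

\begin{thm}\label{thm:gen}
Let $y$ be an RM point. There are an RM point $x$ with $K_x\ne K_y$ and a principal divisor $D$, supported on points with field $K_x$, such that
\[
H_xK_y\big(J_D[y]^n\big)=H_xH_y\qquad\text{for every }n\geq 1.
\]
Moreover, the Galois group of $H_xK_y\cap H_y$ over $K_y$ is killed by $2$.
\end{thm}

The last assertion says that the auxiliary field $H_xK_y$ contributes at most a multiquadratic part of $H_y/K_y$.

\subsection{Contents}

Section~\ref{sec:curves} collects what we need about Drinfeld modular curves and the divisors $Z_x$. Section~\ref{sec:cocycles} constructs $J_D$ and proves \eqref{eq:structure}. The rest of Theorem~\ref{thm:main} is proved in Section~\ref{sec:values}, and Theorem~\ref{thm:gen} in Section~\ref{sec:gen}.

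\section{Drinfeld modular curves with pole \texorpdfstring{$\p$}{p}}\label{sec:curves}

Throughout, Drinfeld modules have rank two over the ring $A$ of functions regular away from $\p$. Curves may be disconnected. The Jacobian of a curve means the product of the Jacobians of its geometric components.

\subsection{Definition and basic properties}

For a compact open subgroup $\cK\subset G(\A^\p)$, put
\[
Y_\cK^{\an}=G(k)\backslash\big(\Omega\times G(\A^\p)/\cK\big).
\]
The following results are usually stated for $\GL_2$ and small level. Our curves are quotients of those by finite groups, and the statements pass to such quotients.

\begin{thm}\label{thm:facts}
${}$
\begin{itemize}
\item[(1)] {\rm(\cite{Dr}, \cite{Ge86})} The space $Y_\cK^\an$ comes from a smooth affine curve $Y_\cK$ over $k$, with a smooth compactification $X_\cK$. Changes of level and Hecke correspondences are defined over $k$. The cusps form the finite set $G(k)\backslash(\PP^1(k)\times G(\A^\p)/\cK)$.
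\item[(2)] {\rm(\cite{Dr}, \cite{GR})} For a prime $\ell\neq\operatorname{char}k$, the $G(\A^\p)$-module $\varinjlim_\cK H^1(X_{\cK,\C},\overline\Q_\ell)$ is a direct sum of prime-to-$\p$ parts of cuspidal automorphic representations.
\item[(3)] {\rm(\cite{Ge00})} A divisor supported on the cusps, of degree zero on each geometric component, is torsion in $\Jac X_\cK$.
\item[(4)] {\rm(\cite{Dr}, \cite{Ha})} Let $\tau\in\Omega$ generate a separable quadratic extension $K/k$, with embedding $\iota:K\to\Mat_2(k)$ as in Section~\ref{sec:prelim}. Each point $[\tau,g]$ is defined over a finite abelian extension of $K$. For one of the two usual normalizations of the Artin map, which we adopt, an idele $a$ of $K$ sends it to $[\tau,\iota(a^\p)g]$.
\end{itemize}
\end{thm}

Let $\cK_0,\cK_1\subset G(k_\infty)$ be the stabilizers of $v_0$ and of one of its neighbours, and put $I=\cK_0\cap\cK_1$. Since $G(k)\setminus G_+$ is nonempty and interchanges $\cV_0$ and $\cV_1$, we have
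\[
Y=G_+\backslash(\cX\times\cE)=Y_{U\times I},\qquad
Y_i:=G_+\backslash(\cX\times\cV_i)=Y_{U\times\cK_i}.
\]
Put $Y_\cV=Y_0\sqcup Y_1$, with compactification $X_\cV$. The maps $o$ and $t$ induce finite morphisms $\pi_i:Y\to Y_i$. By strong approximation for $\SL_2$, each $\Gamma_g$ is transitive on $\cE$, on $\cV_0$ and on $\cV_1$. Hence each $\pi_i$ is bijective on geometric components, and $Y$ has
\[
h_U:=\#\big(G_+\backslash G(\A^S)/U\big)
\]
such components.

Let $\widetilde\cK\subset\GL_2(\A^\p)$ be the inverse image of $U\times I$. Choose a nonzero ideal $\mathfrak n$ of $A$, with at least two prime factors, whose principal congruence subgroup $\cK(\mathfrak n)$ lies in $\widetilde\cK$. Let $M$ be the fine moduli scheme of level $\mathfrak n$. Then
\begin{equation}\label{eq:fine}
Y=M_k/\Delta,\qquad\Delta=\widetilde\cK/k^\times\cK(\mathfrak n),
\end{equation}
and the finite group $\Delta$ acts freely on a dense open subset. The same description applies to $Y_0\cong Y_1$. The uniformization of $M$ is unramified, so the stabilizers in $G_+$ of the points of $\cX\times\cV$ have bounded order.

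\begin{lem}\label{lem:analytic}
Every divisor on $Y_\cK^\an$ differs from a finitely supported one by the divisor of a meromorphic function. A meromorphic function on $Y_\cK^\an$ with finitely many zeros and poles is rational.
\end{lem}

\begin{proof}
Choose disjoint closed discs $|u|\le1$ around the cusps. On a punctured disc the given divisor $F$ has the form $\sum m_n(u_n)$, where the sum is finite or $u_n\to0$. It is the divisor of the convergent product $\prod(1-u_n/u)^{m_n}$. So $\cO(F)$ is trivial on the punctured discs and extends to a line bundle on $X_\cK^\an$. By rigid GAGA \cite{FvdP}, the extension has a meromorphic section that is nonzero on each component. This proves the first claim.

An analytic function without zeros on a punctured disc has a single dominant term in its Laurent series at all radii. It is therefore a power of $u$ times a unit on the full disc. Thus a function as in the second claim is meromorphic on $X_\cK^\an$, and GAGA applies.
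\end{proof}

\subsection{The coboundary of the tree}

On divisors, put
\[
d=\pi_1^*-\pi_0^*\quad\text{(from $Y_\cV$ to $Y$)},\qquad
d^t=(-\pi_{0*},\pi_{1*})\quad\text{(from $Y$ to $Y_\cV$)}.
\]
We also write $d$ for the corresponding operator on functions and divisors on $\cX\times\cV$. Thus $(dh)(x,e)=h(x,t(e))/h(x,o(e))$. The next statement is a weak form of Ihara's lemma.

\begin{lem}\label{lem:ihara}
The kernel of $d^td$ on $\Pic(Y_{\cV,\C})$ is a torsion group.
\end{lem}

\begin{proof}
Suppose that $\pi_0^*\alpha_0=\pi_1^*\alpha_1$ in $\ell$-adic $H^1$. This class is fixed by $\cK_0$ and $\cK_1$, hence by $\SL_2(k_\infty)$. Local components of cuspidal representations are infinite dimensional, so the class vanishes by Theorem~\ref{thm:facts}(2). Therefore $d:\Jac X_\cV\to\Jac X$ has finite kernel.

Under the principal polarizations $d^t$ is the dual of $d$. Since the pull-back of an ample class by a finite morphism is ample, $d^td$ is an isogeny. By Theorem~\ref{thm:facts}(3), the surjection $(\Jac X_\cV)(\C)\to\Pic(Y_{\cV,\C})$ has finite kernel. It commutes with $d^td$, and the lemma follows.
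\end{proof}

\begin{lem}\label{lem:units}
The group $\cO(Y_{\C})^\times/d\,\cO(Y_{\cV,\C})^\times$ is finitely generated of rank $h_U$.
\end{lem}

\begin{proof}
We first compare the numbers of cusps. Let $P\subset\Gamma_g$ be the stabilizer of a point of $\PP^1(k)$. Its unipotent part contains a nonzero fractional ideal of $R$, which is dense in $k_\infty$. The quotient of $\cT$ by this unipotent part is therefore a line. The group $P$ acts on the line by translations, nontrivially since $R^\times$ is infinite. So $P\backslash\cT$ is a finite cycle, with as many edges as vertices. By Theorem~\ref{thm:facts}(1), the curves $Y$ and $Y_\cV$ have the same number $s$ of cusps.

By Theorem~\ref{thm:facts}(3), their unit groups modulo locally constant functions have ranks $s-h_U$ and $s-2h_U$. Every locally constant unit on $Y$ is the coboundary of one on $Y_\cV$. It remains to show that $du=1$ forces $u$ to be locally constant. Such a $u$ gives, for each $g$, a $\Gamma_g$-invariant analytic function on $\Omega$. This function is invariant under nonzero translations that are arbitrarily small at $\p$, so it is constant.
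\end{proof}

\subsection{The divisor of a closed geodesic}

\begin{lem}\label{lem:Z}
Let $x$ be an RM point.
\begin{itemize}
\item[(1)] The pull-back of $Z_x$ to $\cX\times\cE$ is $w_x\sum_{x'\in G_+x}\sum_{e}c_{x'}(e)\,(x',e)$.
\item[(2)] We have $d^tZ_x=0$, and $Z_x$ has degree zero on every geometric component of $X$.
\item[(3)] We have $\sigma Z_x=Z_{\sigma*x}$ for all $\sigma\in\Gal(\ks/K_x)$. In particular $Z_x$ is defined over $H_x$.
\end{itemize}
\end{lem}

\begin{proof}
The points $[x,e]$ in \eqref{eq:Z} are distinct, and each $(x,e)$ has a stabilizer of order $w_x$. This gives (1).

The two edges of $c_x$ at any one of its vertices have opposite signs. Hence $\pi_{0*}Z_x=\pi_{1*}Z_x=0$. As $\pi_0$ is bijective on components, (2) follows.

For (3), write $x=(\tau,g)$. Represent $\sigma$, on a finite abelian extension that contains $H_x$ and over which all the $[x,e]$ are defined, by an idele $a$. After multiplying $a$ by an element of $K_x^\times$, we may assume $a_\infty\in K_{x,\infty}^+$. Theorem~\ref{thm:facts}(4) gives
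\[
\sigma[\tau,g,e]=[\tau,\iota_x(a^S)g,\iota_x(a_\infty)e].
\]
The points $x$ and $\sigma*x$ have the same geodesic and the same stabilizer. The element $\iota_x(a_\infty)$ translates that geodesic by an even amount. It therefore permutes $\langle\gamma_x\rangle\backslash c_x$ and preserves the signs.
\end{proof}

By (1), each $Z_x$ is nonzero, and distinct orbits give divisors with disjoint supports.

\section{The structure of RM cocycles}\label{sec:cocycles}

We first pass from rational functions to cocycles, and then prove that the passage can be reversed.

\subsection{Cocycles from rational functions}\label{sec:construct}

For an RM divisor $D$, define a divisor on $\cX\times\cV$ by
\[
E_D:=\sum_{x}\sum_{v\in\cV}n_xw_x\big\langle[v_0,v],c_x\big\rangle\,(x,v).
\]
By Lemma~\ref{lem:Z}(1), it is locally finite and $dE_D$ is the pull-back of $Z_D$. We regard functions and divisors on $\cX$ as living on $\cX\times\cV$, independently of $v$. Then a cocycle $J$ has divisor $D$ if and only if
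\begin{equation}\label{eq:divJ}
\dv J(\gamma)=\gamma E_D-E_D\qquad\text{for all }\gamma\in G_+ .
\end{equation}

\begin{lem}\label{lem:value}
Let $h$ be a meromorphic function on $\cX\times\cV$ with divisor $E_D$, and suppose that $\varphi=dh$ is $G_+$-invariant. Then $J(\gamma)=\gamma h/h$ is an RM cocycle with divisor $D$, and $J[y]=\varphi(Z_y)$ for every RM point $y$ outside the support of $D$.
\end{lem}

\begin{proof}
We have $d(\gamma h/h)=1$, so $\gamma h/h$ does not depend on $v$. It is a cocycle satisfying \eqref{eq:divJ}. For a vertex $v$ of $c_y$,
\[
J(\gamma_y^{-1})(y)=\frac{h(y,\gamma_yv)}{h(y,v)}=\prod_{e\in[v,\gamma_yv]}\varphi(y,e)^{c_y(e)}=\varphi(Z_y).\qedhere
\]
\end{proof}

Suppose that $D$ is principal, and choose $\varphi_D$ with $\dv\varphi_D=Z_D$ on $X_{\C}$. Put
\[
h_D(x,v):=\prod_{e\in\cE}\varphi_D(x,e)^{[v_0,v](e)},\qquad J_D(\gamma):=\gamma h_D/h_D .
\]
Then $dh_D=\varphi_D$ and $\dv h_D=E_D$. Hence $J_D$ is an RM cocycle with divisor $D$, and
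\begin{equation}\label{eq:value}
J_D[y]=\varphi_D(Z_y).
\end{equation}
The signs along a path of even length sum to zero. So $J_D$ does not change when $\varphi_D$ is multiplied by a locally constant function.

\begin{rem}\label{rem:trans}
The same formula attaches a cocycle to any rational function $\varphi$ on $X_{\C}$ that is nonzero on every component. If $\varphi$ has no zeros or poles above the orbit of $y$, the value at $y$ is $\varphi(Z_y)$. For general $\varphi$ this is transcendental over $k$.
\end{rem}

\subsection{Rational functions from cocycles}

\begin{prop}\label{prop:key}
Let $J$ be an RM cocycle with divisor $D$. There are $N\ge1$ and a rational function $\varphi$ on $Y_{\C}$ with divisor $NZ_D$ such that $J[y]^N=\varphi(Z_y)$ for all RM points $y$ outside the support of $D$.
\end{prop}

\begin{proof}
\emph{Step 1: a primitive on the vertices.} Let $\mathcal L$ be the sheaf on $Y_\cV^\an$ whose sections over an open set are the meromorphic functions $h$ on its inverse image in $\cX\times\cV$ with
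\[
\dv h\ge E_D,\qquad\gamma h=J(\gamma)h\quad(\gamma\in G_+).
\]
The curve $Y_\cV^\an$ has an admissible covering by quotients $\Lambda\backslash V$, where $V\subset\cX\times\cV$ is a connected affinoid with finite stabilizer $\Lambda$, disjoint from its other translates (see \cite{Dr}, \cite{GR}).

By \eqref{eq:divJ}, the twisted action $h\mapsto J(\lambda)^{-1}\lambda h$ of $\Lambda$ preserves the invertible $\cO(V)$-module $\{h:\dv h\ge E_D\}$. The invariants form a finite torsion-free $\cO(V)^\Lambda$-module, whose formation commutes with flat base change. As $\Lambda$ acts faithfully on $V$, this module has rank one by Hilbert's Theorem 90. Thus $\mathcal L$ is a line bundle.

The analytification of an affine curve is a Stein space. By Kiehl's Theorem A \cite{Ki}, coherent sheaves on it are generated by global sections. We obtain a meromorphic function $h$ on $\cX\times\cV$, nonzero on every component, with $J(\gamma)=\gamma h/h$.

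\emph{Step 2: removing essential singularities.} The divisor $\dv h-E_D$ is $G_+$-invariant, and point stabilizers have bounded order. After replacing $(J,D,h)$ by $(J^n,nD,h^n)$ for suitable $n$, it is therefore the pull-back of a divisor $F$ on $Y_\cV^\an$. Multiplying $h$ by an invariant function does not change $J$. So by Lemma~\ref{lem:analytic} we may assume that $F$ has finite support.

Since $J(\gamma)$ is independent of $v$, the function $dh$ is invariant. It descends to a meromorphic function on $Y^\an$ with divisor $Z_D+dF$. By Lemma~\ref{lem:analytic}, this function is rational.

\emph{Step 3: removing $F$.} The divisor $Z_D+dF$ is principal on $Y_{\C}$, so its image under $d^t$ is principal on $Y_{\cV,\C}$. By Lemma~\ref{lem:Z}(2), that image is $d^tdF$. Lemma~\ref{lem:ihara} shows that a positive multiple of $F$ is the divisor of a rational function. Raising to a further power and dividing $h$ by this function, we reach $\dv h=E_D$. Now $\varphi=dh$ has the required properties by Lemma~\ref{lem:value}.
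\end{proof}

\subsection{Proof of the formula \texorpdfstring{\eqref{eq:structure}}{for RM values}}

Take $N$ and $\varphi$ from Proposition~\ref{prop:key}. On $X_{\C}$, the divisor $\dv\varphi-NZ_D$ is cuspidal, and it has degree zero on each component by Lemma~\ref{lem:Z}(2). By Theorem~\ref{thm:facts}(3), after replacing $N$ and $\varphi$ by a multiple and the corresponding power, $ND$ is principal and
\[
\varphi=u\cdot\varphi_{ND}\qquad\text{with }u\in\cO(Y_{\C})^\times.
\]

Let $\chi_1,\dots,\chi_{h_U}$ be the indicator functions of the points of $G_+\backslash G(\A^S)/U$. By the chain rule,
\[
j_i(\gamma)(z,g):=\big((\gamma^{-1})'(z)\big)^{\chi_i(g)}
\]
is an RM cocycle with divisor zero. Its value at $y=(\tau,g)$ is $\varepsilon_y^{\chi_i(g)}$. Proposition~\ref{prop:key} gives units $u_i$ on $Y_{\C}$ and integers $N_i\geq1$ with $u_i(Z_y)=\varepsilon_y^{N_i\chi_i(g)}$.

Elements of $d\,\cO(Y_{\cV,\C})^\times$ take the value $1$ on every $Z_y$, because $d^tZ_y=0$. Every component of $\cX$ contains RM points, and $\varepsilon_y$ has infinite order. Hence the $u_i$ are independent in the group of Lemma~\ref{lem:units}, and they span a subgroup of finite index. So a positive power of $u$ is a product of powers of the $u_i$ and a coboundary. Evaluating at $Z_y$ and using \eqref{eq:value} gives \eqref{eq:structure}. \qed

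\section{Arithmetic of the RM values}\label{sec:values}

In this section $D$ is principal and $y$ lies outside its support.

\subsection{Algebraicity, reciprocity and symmetry}\label{sec:alg}

Let $L\subset\ks$ be a field over which $Z_D$ is defined. By flat base change, $H^0(X_L,\cO(-Z_D))$ is free of rank one over $H^0(X_L,\cO)$. So $\varphi_D$ can be chosen over $L$. By Lemma~\ref{lem:Z}(3) we may take $L=H_D$, and $Z_y$ is defined over $H_y$. Part (1) of Theorem~\ref{thm:main} now follows from \eqref{eq:value}.

For $\sigma$ as in part (2), the function $\sigma\varphi_D$ has divisor $Z_{\sigma*D}$. Hence $\sigma*D$ is principal and
\[
\sigma\big(\varphi_D(Z_y)\big)=(\sigma\varphi_D)(Z_{\sigma*y})=J_{\sigma*D}[\sigma*y].
\]
Part (3) is Weil's reciprocity law $\varphi_D(\dv\varphi_{D'})=\varphi_{D'}(\dv\varphi_D)$ on $X$. \qed

\subsection{Reduction of RM points}\label{sec:red}

Let $\q$ be good, and take $\mathfrak n$ prime to $\q$ in \eqref{eq:fine}. Let $W$ be the valuation ring of a finite extension of the completed maximal unramified extension of $k_\q$. We take it compatible with $\ord$ and large enough for all the points and functions below to be defined over its fraction field. We use three known facts.

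\begin{itemize}
\item[(a)] The scheme $M_W$ is open in a smooth proper curve $\overline M$ over $W$, on which $\Delta$ acts (\cite{Dr}, \cite{Le}). CM points lie in $M(W)$.
\item[(b)] A Drinfeld module with CM by $K$ has supersingular reduction if $\q$ does not split in $K$. If $\q$ splits, the reduction is ordinary with endomorphism algebra $K$. The supersingular modules over the residue field of $W$ form one isogeny class, with endomorphism algebra $B$ (see \cite{Ge91}).
\item[(c)] Deforming a Drinfeld module is equivalent to deforming its $\q$-divisible module \cite[\S5]{Dr}. Let $L/k_\q$ be a separable quadratic extension with uniformizer $\varpi_L$. The formal $O_\q$-module of height two, with an embedding $\psi:O_L\to O_{B,\q}$, has a unique lifting as a formal $O_L$-module, and this lifting is rigid. Its endomorphism ring modulo $\varpi_L^n$ is $\psi(O_L)+\psi(\varpi_L)^{n-1}O_{B,\q}$ \cite{Gr}.
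\end{itemize}

Fix a supersingular module $\rho_0$ and a basis of its rational Tate module away from $\q$. This identifies $B$ with $\Mat_2$ at all places other than $\p$ and $\q$. In particular $B^\times$ acts on $\cT$. Let $G'$ be the projective unit group of $B$, and let $U'\subset G'(\A^S)$ be the product of $U^\q$ and the image of $O_{B,\q}^\times$.

Let $x=(\tau,g)$ be an RM point such that $\q$ does not split in $K_x$. The points of $M$ above the points $[x,e]$, $e\in\cE$, come from one Drinfeld module $\rho_x$ by quasi-isogenies that are scalar multiples of isomorphisms on $\q$-divisible modules. Choose a quasi-isogeny from the reduction of $\rho_x$ to $\rho_0$. It yields an embedding $\psi_x:K_x\to B$. On Tate modules it yields an element $r_x$ of $\GL_2$ over the adeles away from $\p$ and $\q$, with $r_x\iota_xr_x^{-1}=\psi_x$. Composing with an element of $B^\times$, we arrange that $\ord_\infty\det r_x$ is even.

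Put $c'_x=r_{x,\infty}c_x$. Define $g'_x\in G'(\A^S)/U'$ to be $r_xg$ away from $\q$. Its component in $B_\q^\times/k_\q^\times O_{B,\q}^\times\cong\Z/2$ is the parity of the height of the chosen quasi-isogeny. We call $(\psi_x,c'_x,g'_x)$ the \emph{reduction} of $x$. Through $\iota_x$ we regard $\gamma_x$ as an element of $K_x^\times/k^\times$.

\subsection{Factorization}

We prove Theorem~\ref{thm:main}(4). For distinct $P,Q\in M(W)$, let $(P\cdot Q)$ be the valuation of the ideal of $W$ defining the locus where they agree.

Pull $\varphi_D$ back to $\overline M$. Its divisor is the closure of the pull-back of $Z_D$, plus a combination of components of the special fibre. Since $\overline M$ is smooth and proper, these components correspond to the geometric components of the generic fibre. Their multiplicities are $\Delta$-invariant, so they depend only on the underlying component of $X$. By Lemma~\ref{lem:Z}(2), they contribute nothing to $\varphi_D(Z_y)$.

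Let $P_{x,e}\in M(W)$ be a lift of $[x,e]$. We obtain
\begin{equation}\label{eq:int}
\ord J_D[y]=\sum_{(x)}n_x\sum_{\substack{e_1\in\langle\gamma_x\rangle\backslash c_x\\ e_2\in\langle\gamma_y\rangle\backslash c_y}}c_x(e_1)c_y(e_2)\sum_{u\in\Delta}(uP_{x,e_1}\cdot P_{y,e_2}).
\end{equation}
If $\q$ splits in $K_x$ or in $K_y$, then by (b) and $K_x\neq K_y$ the two reductions are not isogenous, and the term of $x$ vanishes. This proves the first assertion. From now on $\q$ splits in neither field.

A nonzero term of the inner sum comes from an isomorphism, necessarily unique, from the reduction of $P_{y,e_2}$ to that of $uP_{x,e_1}$. Through the chosen quasi-isogenies it gives an element $b\in G'(k)$ with
\begin{equation}\label{eq:b}
bg'_y=g'_x,\qquad b\,r_{y,\infty}e_2=r_{x,\infty}e_1\quad\text{as directed edges}.
\end{equation}
Conversely, suppose that $b$ satisfies \eqref{eq:b}. A lift of $b$ to $B^\times$ matches the two level structures up to an element of $\widetilde\cK$. The class $u\in\Delta$ of this element does not depend on the lift. So the nonzero terms correspond bijectively to the solutions of \eqref{eq:b}. The second condition in \eqref{eq:b} forces the norm of $b$ to have even valuation at $\infty$.

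Since $x$ and $y$ are maximal at $\q$, the two $\q$-divisible modules are the liftings in (c) attached to $\psi_x$ and $b\psi_yb^{-1}$. Interchanging their roles if necessary, assume that $\q$ is inert in $K_y$. By rigidity, the liftings agree modulo an ideal of $W$ exactly when $b\psi_y(O_{K_y,\q})b^{-1}$ acts on the first one modulo that ideal.

If $\q$ is inert in $K_x$, then (c) shows that the intersection number is $m_\q(\psi_x,b\psi_yb^{-1})$. If $\q$ ramifies in $K_x$, then modulo $\varpi_{K_x}^2$ the endomorphism ring of the first lifting has the same residue field as $O_\q$. It cannot contain the unramified quadratic ring, so the intersection number is $\ord\varpi_{K_x}=1/2$.

Thus the coefficient of $n_x$ in \eqref{eq:int} is the sum of
\[
m_\q(\psi_x,b\psi_yb^{-1})\,c'_x(e)\,c'_y(b^{-1}e)
\]
over the pairs $(b,e)$, modulo $\langle\gamma_x\rangle\times\langle\gamma_y\rangle$. Because $K_x\ne K_y$, this group acts freely on the elements $b$. Summing first over $e\in\cE$ gives $\langle c'_x,bc'_y\rangle$, which is the stated formula. \qed

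\section{Generation of narrow ring class fields}\label{sec:gen}

We construct principal divisors with Hecke operators, and then separate their values by letting an RM point approach a zero or pole.

\subsection{Principal divisors from Hecke operators}

Fix an RM point $y=(\tau,g)$ and put $K=K_y$. Choose a good place $\mathfrak l$, inert in $K$, at which $y$ is maximal. Let $T$ be the Hecke correspondence on $X$ at $\mathfrak l$. It replaces $g_{\mathfrak l}$ by the sum of its neighbours in the tree of $G(k_{\mathfrak l})$. It is defined over $k$ and equal to its transpose. Choose a monic polynomial $P\in\Z[t]$ with $P(T)=0$ on $\Jac X$.

\begin{lem}\label{lem:hecke}
For every RM point $x$ there is a unique RM divisor $D_x$ with $Z_{D_x}=P(T)Z_x$. It is principal, and it is supported on points with field $K_x$. Moreover:
\begin{itemize}
\item[(1)] the divisors $D_{\sigma*y}$, for $\sigma\in\Gal(H_y/K)$, are nonzero and have disjoint supports;
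\item[(2)] $J_{D_x}[x']=J_{D_{x'}}[x]$ whenever $K_x\ne K_{x'}$.
\end{itemize}
\end{lem}

\begin{proof}
The element $\gamma_x$ permutes the neighbours of $x$ at $\mathfrak l$. An orbit of length $n$ containing $x_1$ contributes
\[
\sum_{e\in\langle\gamma_x^n\rangle\backslash c_x}c_x(e)[x_1,e]
\]
to $TZ_x$, and this is a positive integral multiple of $Z_{x_1}$. Hence $D_x$ exists. It is unique by Lemma~\ref{lem:Z}(1), and principal by Lemma~\ref{lem:Z}(2).

Let $x_1=(\tau_1,g_1)$ have field $K$. The group $\iota_{x_1}(K_{\mathfrak l}^\times)$ fixes exactly one vertex of the tree at $\mathfrak l$. Call the distance from that vertex to $g_{1,\mathfrak l}$ the depth of $x_1$. Each $\sigma*y$ has depth zero. The terms of $D_{\sigma*y}$ of depth $\deg P$ come only from the leading term of $P$, so they have positive coefficients and $D_{\sigma*y}\neq0$. Replacing $g_{1,\mathfrak l}$ by the fixed vertex is a $G_+$-equivariant map, and it sends the support of $D_{\sigma*y}$ to the orbit of $\sigma*y$. These orbits are distinct, which proves (1).

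The correspondence $P(T)$ acts by zero on Jacobians. It therefore differs from the divisor of a rational function $\Phi$ on $X\times X$ by fibres of the two projections, taken component by component. We may move these fibres away from the supports of $Z_x$ and $Z_{x'}$. As $Z_x$ has degree zero on each component, $\Phi(Z_x,\cdot)$ has divisor $P(T)Z_x$. Hence
\[
J_{D_x}[x']=\Phi(Z_x,Z_{x'}),\qquad J_{D_{x'}}[x]=\Phi(Z_{x'},Z_x).
\]
Since $P(T)$ is symmetric, the divisor of $\Phi(z,z')/\Phi(z',z)$ consists of fibres. So on each component this ratio is a function of $z$ times a function of $z'$. It takes the value $1$ on $(Z_x,Z_{x'})$, which proves (2).
\end{proof}

\subsection{Values near the divisor}

Let $x_0=(\tau_0,g_0)$ be an RM point with field $K$. Put $\gamma_0=\gamma_{x_0}$, and let $\ell_0$ be its translation length on $\cT$. Choose a nonzero ideal $\mathfrak a$ of $R$ such that $\Gamma_{g_0}$ contains the translations $\delta_b:z\mapsto z+b$ for all $b\in\mathfrak a$. Put $\gamma_b=\delta_b\gamma_0$.

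Let $0\ne b\in\mathfrak a$ tend to zero at $\p$. Then $\gamma_b$ has a fixed point $\tau_b\in\Omega$ with $\tau_b\ne\tau_0$ and $\tau_b\to\tau_0$. By the product formula $|b|_\infty\to\infty$. For a fixed matrix representing $\gamma_0$, the determinant of $\gamma_b$ is constant and its trace is a nonconstant affine function of $b$. So $\gamma_b$ is eventually hyperbolic at $\infty$, and $x_b=(\tau_b,g_0)$ is an RM point.

\begin{lem}\label{lem:near}
There are nonzero $b\in\mathfrak a$, arbitrarily small at $\p$, with $K_{x_b}\ne K$. Let $D$ be a principal divisor supported on points with field $K$, and let $n$ be its coefficient at $x_0$. Then there is $\kappa>0$ such that, for all sufficiently small such $b$,
\[
\big|J_D(\gamma_b^{-1})(x_b)\big|_\p=\kappa\,|\tau_b-\tau_0|_\p^{\,nw_{x_0}\ell_0}.
\]
\end{lem}

\begin{proof}
If $K_{x_b}=K$, the ratio $\varepsilon$ of the eigenvalues of $\gamma_b$ is an $S$-unit of $K$ of norm one. These units form a group of rank one, and each comes from at most two values of $b$, since $\varepsilon+\varepsilon^{-1}+2=(\operatorname{tr}\gamma_b)^2/\det\gamma_b$. So there are $O(\log Q)$ such $b$ with $|b|_\p\le1$ and $|b|_\infty\le Q$. For fixed $\eta>0$, Riemann--Roch gives $\gg Q$ elements of $\mathfrak a$ with $|b|_\p\le\eta$ and $|b|_\infty\le Q$. This proves the first claim.

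Let $\mathbf r$ be the ray in $\cT$ from $v_0$ to the end fixed by the translations. Fix a closed disc in $\Omega$ about $\tau_0$. We claim that only finitely many points $x'=(\tau',g_0)$ in the support of $D$ have $\tau'$ in this disc and $c_{x'}$ sharing an edge with $\mathbf r$.

It suffices to treat one orbit $\tau'=\gamma\tau_1$, with $\gamma\in\Gamma_{g_0}$ having bottom row $(c,d)$. Put
\[
\lambda=\frac{\tau'-\bar\tau'}{\tau_1-\bar\tau_1}=\frac{\det\gamma}{N_{K/k}(c\tau_1+d)}\in k^\times .
\]
The product of the absolute values of $\lambda$ outside $S$ is bounded below, because $\gamma\in g_0Ug_0^{-1}$. Also $|\lambda|_\p$ is the ratio of the distances from $\tau'$ and from $\tau_1$ to $k_\p$, so it is bounded below on the disc. By the product formula, $|\tau'-\bar\tau'|_\infty$ is bounded above. Hence $c_{x'}$ can meet only a fixed finite part of $\mathbf r$. The claim now follows from the local finiteness of the divisor in Lemma~\ref{lem:Z}(1).

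Shrink the disc accordingly. For every vertex $v$ of $\mathbf r$, the function $h_v(z)=h_D((z,g_0),v)$ then has no zero or pole in the disc other than $\tau_0$. So $|h_v(z)|_\p$ depends only on $|z-\tau_0|_\p$. Since $\p$ does not split in $K$, we have $|\varepsilon_{x_0}|_\p=1$. After shrinking again, $\gamma_0$ preserves $|z-\tau_0|_\p$ on the disc.

Choose a vertex $v$ of $\mathbf r$ fixed by $\delta_b$. The cocycle relation and the equality $\delta_b\gamma_0\tau_b=\tau_b$ give
\[
J_D(\gamma_b^{-1})(x_b)=J_D(\gamma_0^{-1})(x_b)\cdot J_D(\delta_b^{-1})(\gamma_0x_b)
=J_D(\gamma_0^{-1})(x_b)\cdot\frac{h_v(\tau_b)}{h_v(\gamma_0\tau_b)} .
\]
The last fraction has absolute value one. The fixed function $J_D(\gamma_0^{-1})$ has order
\[
nw_{x_0}\big\langle[\gamma_0^{-1}v_0,v_0],c_{x_0}\big\rangle=nw_{x_0}\ell_0
\]
at $x_0$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gen}}

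Take $x_0$ in the support of $D_y$. By Lemma~\ref{lem:hecke}(1), it is outside the support of $D_{\sigma*y}$ for every $\sigma\ne1$ in $\Gal(H_y/K)$. Let $b\to0$ as in Lemma~\ref{lem:near}. Then $|J_{D_y}(\gamma_b^{-1})(x_b)|_\p$ tends to $0$ or $\infty$, while the corresponding quantities for the other $D_{\sigma*y}$ are eventually constant. Fix $x=x_b$ with $K_x\neq K$ for which the first quantity differs from all the others.

Up to an element of finite order, $\gamma_b$ is a power of $\gamma_x$. Hence $|J_{D_y}[x]|_\p\ne|J_{D_{\sigma*y}}[x]|_\p$ for $\sigma\neq1$. Put $D=D_x$. By Lemma~\ref{lem:hecke}(2),
\begin{equation}\label{eq:sep}
|J_D[y]|_\p\ne|J_D[\sigma*y]|_\p\qquad\text{for all }\sigma\ne1.
\end{equation}
The divisor $Z_D=P(T)Z_x$ is defined over $H_x$, so by Section~\ref{sec:alg} we may take $\varphi_D$ over $H_x$. Thus $J_D[y]\in H_xH_y$, and an element $\sigma\in\Gal(H_xH_y/H_xK)$ sends it to $J_D[\sigma*y]$. By \eqref{eq:sep}, only the identity fixes a positive power of $J_D[y]$. This is the first assertion.

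The subgroup of ideles defining $H_x$ contains the ideles of $k$. By class field theory, $H_x/k$ is therefore Galois, and each element of its Galois group that is nontrivial on $K_x$ has order two. Since $K\ne K_x$, the subgroup $\Gal(H_xK/K)$ contains such elements. They form the complement of a proper subgroup, so they generate it. Consequently its abelian quotient $\Gal((H_xK\cap H_y)/K)$ is killed by $2$. \qed

\end{document}
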